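# Dirichlet heat kernel estimates for stable processes on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha\in(0,2)$ and let $X$ be a symmetric $\alpha$-stable process on a Carnot group, with jump kernel comparable to that of the fractional sub-Laplacian. We obtain sharp two-sided estimates for its Dirichlet heat kernel and Green function in every bounded $C^{2,\eta}$ open subset of a step two group, with no assumption on the characteristic set. In groups of arbitrary step we obtain such estimates for all bounded smooth open sets that satisfy a two-sided corkscrew condition. As an application, we determine the critical Hölder exponent in the Dirichlet problem for the fractional sub-Laplacian on step two groups. In convex sets the solutions are $C^{\alpha/2}$ up to the boundary, while Hopf's lemma fails at every characteristic point.

## 1. Introduction and main results

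The boundary behavior of stable processes in smooth Euclidean open sets is described by the single function $\delta_D^{\alpha/2}$, where $\delta_D$ is the distance to the complement. It gives the decay of the Dirichlet heat kernel [9] and the optimal regularity in the Dirichlet problem [24]. In rougher sets the heat kernel still factorizes into the free kernel and two survival probabilities; see [4] for $\mathbb R^d$ and [13] for metric measure spaces. Such a factorization does not determine the survival probabilities.

On Carnot groups there is a developed interior theory of non-local equations [15, 21]. On the Heisenberg group, Hölder continuity up to the boundary is known with an unspecified exponent; see the survey [23]. Heat content and Dirichlet eigenvalues were studied recently in [17, 26]. To our knowledge, the sharp boundary decay has remained open, even for a Euclidean ball in the Heisenberg group. The main obstacle is the presence of characteristic points. Their effect on the sub-Laplacian itself was found by Jerison [20]; see [1] for a recent account. The aim of this paper is to determine this decay.

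Let $\mathbb G$ be a Carnot group of step $m$, with Lie algebra $V_1\oplus\dots\oplus V_m$ and homogeneous dimension $Q=\sum_k k\dim V_k\ge2$. We use exponential coordinates $g=(g_1,\dots,g_m)$ and fix a Euclidean norm $\|\cdot\|$ on each layer. The dilations are $r\circ g=(rg_1,\dots,r^mg_m)$. Let $\nabla_H$, $\Delta_H$ and $d$ be the horizontal gradient, the sub-Laplacian and the Carnot–Carathéodory distance. Put $|g|=d(0,g)$ and $B_r=B(0,r)$, and normalize Lebesgue measure by $\operatorname{vol}(B_r)=r^Q$. We write $f\asymp h$ if $f/h$ stays between two positive constants.

Let $\nu$ be a Borel function on $\mathbb G\setminus\{0\}$ such that
$$\nu(g^{-1})=\nu(g),\qquad \nu(r\circ g)=r^{-Q-\alpha}\nu(g),\qquad \nu(g)\asymp|g|^{-Q-\alpha}.\tag{1.1}$$
Let $X$ be the left-invariant Lévy process with generator
$$\mathcal Lf(x)=\frac12\int_{\mathbb G}\big(f(xg)+f(xg^{-1})-2f(x)\big)\nu(g)\,dg .$$
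One example is the fractional sub-Laplacian $-(-\Delta_H)^{\alpha/2}$. Another, on the Heisenberg group $\mathbb H^N$, is the conformally invariant fractional sub-Laplacian [16, 25], whose kernel is a power of the Korányi gauge. By [11, 12], $X$ has a continuous symmetric transition density satisfying
$$p(t,x,y)\asymp\frac{t}{(t^{1/\alpha}+d(x,y))^{Q+\alpha}}.\tag{1.2}$$
For an open set $D$, let $\tau_D=\inf\{t\ge0:X_t\notin D\}$ and $\delta_D(x)=d(x,D^c)$. Let $p_D$ be the transition density of $X$ killed at $\tau_D$, and let $G_D=\int_0^\infty p_D\,dt$.

A *cone* is a dilation invariant open subset of $\mathbb G\setminus\{0\}$. We show in Proposition 3.3 that every non-empty cone $\Gamma$ has an exponent $\beta(\Gamma)\in[0,\alpha)$ such that, for each fixed $y\in\Gamma$,
$$\mathbb P_y(\tau_\Gamma>t)\asymp t^{-\beta(\Gamma)/\alpha},\qquad t\ge1.\tag{1.3}$$
For the Euclidean fractional Laplacian this is the exponent of [2]. Set $\beta(\emptyset)=\alpha$. For $x\in D$, define
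$$\Gamma_{x,r}=\Big\{g\ne0:\ x\big(\tfrac r{|g|}\circ g\big)\in D\Big\},\qquad \Psi(x,R)=\exp\Big(-\int_0^R\beta(\Gamma_{x,r})\frac{dr}r\Big).\tag{1.4}$$
Thus $\Gamma_{x,r}$ is the cone over the section of $D$ by the sphere of radius $r$ about $x$. Formulas of this shape go back to the distortion theorems of Ahlfors and Warschawski [27].

Let $n\ge1$ and $\eta\in(0,1]$. We call $D$ a $C^{n,\eta}$ open set if $D=\{\rho>0\}$, where $\rho$ is locally $C^{n,\eta}$ in the Euclidean sense and has no critical point on $\{\rho=0\}$. Following [8], $D$ is of *type at most $n$* if at each boundary point some left-invariant vector field from the first $n$ layers is transversal to $\partial D$. This is automatic if $n\ge m$. The characteristic set is
$$\Sigma=\{z\in\partial D:\nabla_H\rho(z)=0\}.$$
We use the following two-sided corkscrew condition.

**(C)** There is $\kappa\in(0,1)$ such that, for $A=D$ and for $A=D^c$, the set $A\cap B(y,r)$ contains a ball of radius $\kappa r$ whenever $y\in A$ and $0<r\le1$.

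**Theorem 1.1.** *Let $D$ be a bounded $C^{n,\eta}$ open set of type at most $n$ that satisfies* (C), *and let $T>0$. The following hold uniformly in $x,y\in D$.*

(i) *For $0<t\le T$, we have $\mathbb P_x(\tau_D>t)\asymp\Psi(x,t^{1/\alpha})$ and*
$$p_D(t,x,y)\asymp\Psi(x,t^{1/\alpha})\,\Psi(y,t^{1/\alpha})\,p(t,x,y).$$

(ii) *For $t\ge T$, with $\lambda_1>0$ the first Dirichlet eigenvalue of $-\mathcal L$ in $D$,*
$$p_D(t,x,y)\asymp e^{-\lambda_1t}\,\Psi(x,1)\Psi(y,1).$$

(iii) *We have $\mathbb E_x\tau_D\asymp\Psi(x,1)$ and*
$$G_D(x,y)\asymp\Psi(x,d(x,y))\,\Psi(y,d(x,y))\,d(x,y)^{\alpha-Q}.$$

In step two, condition (C) is automatic (compare [22]) and $\Psi$ is a product of two powers. Let $P_{x,k}$ be the part of the Taylor expansion of $g\mapsto\rho(xg)$ at $0$ that is homogeneous of degree $k$ under dilations. For $x\in\overline D$ put
$$\ell(x)=\delta_D(x)+\|\nabla_H\rho(x)\|,\qquad \beta(x)=\beta(\{P_{x,2}>0\}).$$

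**Theorem 1.2.** *Let $D$ be bounded and $R_0>0$. In both cases below* (C) *holds, and the estimate is uniform in $x\in D$ and $0<R\le R_0$.*

(i) *If $D$ is $C^{1,\eta}$ and $\Sigma=\emptyset$, then $\Psi(x,R)\asymp(1\wedge\delta_D(x)/R)^{\alpha/2}$.*

(ii) *If $D$ is $C^{2,\eta}$ of type at most two, in particular if $D$ is any $C^{2,\eta}$ open set in a step two group, then*
$$\Psi(x,R)\asymp\Big(1\wedge\frac{\delta_D(x)}R\Big)^{\alpha/2}\Big(1\wedge\frac{\ell(x)}R\Big)^{\beta(x)-\alpha/2}.\tag{1.5}$$

The next result shows that the second factor in (1.5) cannot be dropped. Part of it uses the following condition, which holds for both operators named after (1.1); see Lemma 6.1.

**(U)** For each $b\in V_2\setminus\{0\}$, the image of $\nu(g)dg$ under $g\mapsto(g_1,b\cdot g_2)$ has a density that is an even unimodal function of the last variable.

**Theorem 1.3.** (i) *On $\mathbb H^N$, the function $\lambda\mapsto\beta(\{g_2>\lambda\|g_1\|^2\})$ is continuous and non-decreasing. It tends to $0$ as $\lambda\to-\infty$ and to $\alpha$ as $\lambda\to+\infty$.*

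(ii) *If* (U) *holds, then $\beta(\{b\cdot g_2>0\})>\alpha/2$ for every $b\in V_2\setminus\{0\}$.*

For bounded $f$, the solution of $-\mathcal Lu=f$ in $D$, $u=0$ in $D^c$, is $u=G_Df$. Below, $C^\gamma(\mathbb G)$ is the Hölder space of the metric $d$.

**Corollary 1.4.** *Let $D$ be a bounded $C^{2,\eta}$ open set in a step two group, and let $u=G_Df$ with $f$ bounded. Put $\beta_D=\min_{z\in\Sigma}\beta(z)$, with $\beta_D=\infty$ if $\Sigma=\emptyset$.*

(i) *We have $|u(x)|\le C\|f\|_\infty\,\delta_D(x)^{\alpha/2}\ell(x)^{\beta(x)-\alpha/2}$. If $f\ge0$ and $\int_Df>0$, the reverse inequality holds with a constant depending on $f$.*

(ii) *Let $\mathcal L=-(-\Delta_H)^{\alpha/2}$. If $0<\gamma\le\alpha/2$ and $\gamma<\beta_D$, then $\|u\|_{C^\gamma(\mathbb G)}\le C\|f\|_\infty$. If $\gamma>\frac\alpha2\wedge\beta_D$, then $G_D1\notin C^\gamma(\mathbb G)$.*

(iii) *If $D$ is convex in exponential coordinates and* (U) *holds, then $\beta_D>\alpha/2$, and $u(x)/\delta_D(x)^{\alpha/2}\to0$ as $x\to z$ for every $z\in\Sigma$.*

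So for the fractional sub-Laplacian, the Euclidean $C^{\alpha/2}$ estimate survives in convex sets, but Hopf's lemma $u\ge c\,\delta_D^{\alpha/2}$ fails at their characteristic points. Without convexity, the Hölder exponent can be arbitrarily small even when the boundary is real analytic (Example 7.1). In step three and higher, (C) is an additional hypothesis, and we do not treat smooth sets that violate it.

Our proof of Theorem 1.1 uses no barriers. Seen from $x$, the scales split into at most $n+1$ ranges, and in each range $D$ is close to a cone. The errors are summable over dyadic scales, uniformly in $x$. The main step, Proposition 3.2, shows that summable errors change mean exit times only by a bounded factor.

Section 2 contains basic exit time estimates. Section 3 proves the stability result and constructs $\beta(\Gamma)$. The boundary decay and Theorem 1.2 are obtained in Section 4, and Theorem 1.1 in Section 5. Section 6 proves Theorem 1.3 and Corollary 1.4, and Section 7 gives examples. The constants $c,C>0$ may change from line to line and may always depend on $\mathbb G$, $\alpha$ and $\nu$.

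## 2. Exit time estimates

For an open set $U$, put
$$\mathsf e_U(y,r)=\mathbb E_y\tau_{U\cap B(y,r)}.$$
We first record some standard facts. Scaling and (1.2) give
$$\mathbb E_y\tau_{B(y,r)}=cr^\alpha,\qquad \sup_z\mathbb E_z\tau_{B(y,r)}\le Cr^\alpha.\tag{2.1}$$
Let $W$ be bounded and open, and let $f\ge0$ vanish on $[0,\infty)\times\overline W$. For $y\in W$, the Lévy system formula reads
$$\mathbb E_yf(\tau_W,X_{\tau_W})=\mathbb E_y\int_0^{\tau_W}\!\!\int f(s,v)\,\nu(X_s^{-1}v)\,dv\,ds.\tag{2.2}$$
Dynkin's formula, applied to a rescaled smooth function that equals $1$ at $y$ and vanishes off $B(y,r)$, gives
$$\mathbb P_y\big(X_{\tau_{U\cap B(y,r)}}\in U\big)\le Cr^{-\alpha}\mathsf e_U(y,r).\tag{2.3}$$
If $|y|\ge4r$, the expected total time spent in $B_{2r}$ is at most $Cr^Q|y|^{\alpha-Q}$. After a visit to $B_r$ it is at least $cr^\alpha$. Hence
$$\mathbb P_y(X\text{ hits }B_r)\le C(r/|y|)^{Q-\alpha}.\tag{2.4}$$
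For every $K>0$,
$$\mathbb P_y(\tau_{B(y,r)}>Kr^\alpha)=c(K)>0.\tag{2.5}$$
Indeed, $\int_{B_{1/2}}\mathbb P_y(\tau_{B_{1/2}}>K)\,dy>0$ by the spectral theorem, and $B_{1/2}\subset B(y,1)$ for $y\in B_{1/2}$.

Finally, a horizontal line through $w$ is isometric to $\mathbb R$. So for any $w,y$ and $s>0$ there is $w'$ with
$$d(w,w')=s/2,\qquad d(y,w')\ge s/2.\tag{2.6}$$

**Lemma 2.1.** *Let $U$ be open, $y\in U$ and $t=r^\alpha$.*

(i) *$\mathsf e_U(y,2r)\le C\mathsf e_U(y,r)$ and $\mathbb P_y(\tau_U>t)\le C\mathsf e_U(y,r)/t$.*

(ii) *If $B(w,\lambda r)\subset U$ with $0<\lambda\le1$, then*
$$\mathbb P_y\big(X_t\in B(w,\lambda r),\,t<\tau_U\big)\ge c(\lambda)\,\frac{r^Q\,\mathsf e_U(y,r)}{(r+d(y,w))^{Q+\alpha}}.$$

*Proof.* For (i), stop at $\tau_{U\cap B(y,r)}$ and use (2.1), (2.3) and Markov's inequality.

For (ii), put $s=\lambda r$ and $W=U\cap B(y,s/8)$, and take $w'$ from (2.6). By (2.2),
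$$\mathbb P_y\big(\tau_W\le t,\ X_{\tau_W}\in B(w',s/4)\big)\ge c\,\mathbb E_y[\tau_W\wedge t]\,s^Q(r+d(y,w))^{-Q-\alpha}.$$
By (2.5), with probability $c(\lambda)$ the process then stays within $s/4$ of its landing point for a further time $t$. In that case it stays in $B(w,s)$. Moreover,
$$\mathbb E_y\tau_W\le\mathbb E_y[\tau_W\wedge t]+Ct\,\mathbb P_y(\tau_W>t)\le C\,\mathbb E_y[\tau_W\wedge t],$$
and $\mathbb E_y\tau_W\ge c(\lambda)\mathsf e_U(y,r)$ by (i). ∎

**Lemma 2.2.** *For each $\kappa>0$ there are $\theta,C>0$ with the following property. If $\varepsilon>0$ and*
$$\operatorname{vol}(B(y,sr)\setminus U)\ge(\kappa s^Q-\varepsilon)r^Q\qquad\text{for }0<s\le1/2,$$
*then $\mathsf e_U(y,r)\le C\varepsilon^\theta r^\alpha$.*

*Proof.* By scaling, let $r=1$. Put $a=(2\varepsilon/\kappa)^{1/Q}$. By (2.1) we may assume $a\le1/2$. Then $\operatorname{vol}(B(y,s)\setminus U)\ge cs^Q$ for $a\le s\le2$. So for $w\in B(y,1)$ and $s=a+d(y,w)$, (1.2) gives
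$$\mathbb P_w(X_{s^\alpha}\notin U)\ge c_0,$$
with $c_0=c_0(\kappa)>0$. Choose $\gamma\in(0,\alpha)$ so small that $\mathbb E_0(1+|X_1|)^\gamma\le1+c_0/2$. Let
$$u(w)=\mathbb E_w\tau_{U\cap B(y,1)},\qquad M=\sup_w\frac{u(w)}{(a+d(y,w))^{\gamma}}<\infty .$$
Since $u$ vanishes off $U$, for $w$ and $s$ as above,
$$u(w)\le s^\alpha+M\,\mathbb E_w\big[(s+d(w,X_{s^\alpha}))^\gamma;\,X_{s^\alpha}\in U\big]\le s^\alpha+M(1-c_0/2)s^\gamma.$$
Thus $M\le4+(1-c_0/2)M$, and $u(y)\le8a^\gamma/c_0$. ∎

## 3. Stability of exit times and exponents of cones

We say that $U$ is *$\kappa$-fat on an interval $I$* if $U\cap B_r$ contains a ball of radius $\kappa r$ for every $r\in I$. Put
$$u_R(y)=\mathbb E_y\tau_{U\cap B_R},\qquad J_U(r,R)=1+\int\frac{u_R(v)}{(r+|v|)^{Q+\alpha}}\,dv.$$
We drop the subscript $U$ when there is no ambiguity. For $r\le r'$,
$$J(r',R)\le J(r,R)\le(r'/r)^{Q+\alpha}J(r',R),\qquad 1\le J(r,R)\le1+C(R/r)^\alpha.\tag{3.1}$$
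By Lemma 2.1(i),
$$u_r(y)\asymp\mathsf e(y,r)\qquad\text{for }|y|\le r/2.\tag{3.2}$$
Parts (i) and (ii) of the next lemma are a version, for mean exit times, of the factorization behind the boundary Harnack principle in [5, 6].

**Lemma 3.1.** *Let $U$ be open. The constants below do not depend on $U$, and those in* (i) *do not depend on $\kappa$.*

(i) *For all $r,R>0$ and $|y|\le4r$, we have $u_R(y)\le C\mathsf e(y,r)J(r,R)\le Cr^\alpha J(r,R)$.*

(ii) *Let $r\le R$ and $B(w,\kappa r)\subset U\cap B_r$. Then $u_R\asymp r^\alpha J(r,R)$ on $B(w,\kappa r/2)$, and $u_R(y)\asymp\mathsf e(y,r)J(r,R)$ for $|y|\le r/2$.*

(iii) *Let $U$ be $\kappa$-fat on $[r,R]$. Then $J(r,R)\asymp J(r,s)J(s,R)$ for $r\le s\le R$. Moreover, $J(r,R)\ge c(R/r)^{\gamma_0}$ with $\gamma_0=\gamma_0(\kappa)>0$.*

*Proof.* (i) For $|z|\le6r$, the Markov property and (1.2) give
$$u_R(z)\le r^\alpha+\mathbb E_zu_R(X_{r^\alpha})\le Cr^\alpha J(r,R).$$
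With $W=U\cap B(y,r)$ we have $u_R(y)\le\mathsf e(y,r)+\mathbb E_yu_R(X_{\tau_W})$. On $\{d(y,X_{\tau_W})\le2r\}$ use the last display and (2.3). On the complement use (2.2). Each part is at most $C\mathsf e(y,r)J(r,R)$.

(ii) Only the lower bounds remain. Let $s=\kappa r/10$. If $B(z,s)\subset U\cap B_r$, then (2.1) and (2.2) give
$$u_R(z)\ge cr^\alpha\Big(1+\int_{d(z,v)>s}\frac{u_R(v)}{(r+|v|)^{Q+\alpha}}\,dv\Big).\tag{3.3}$$
Let $y\in B(w,\kappa r/2)$. Taking $z=y$ in (3.3) controls $r^\alpha J(r,R)$ except for the integral $I_0$ over $\{d(y,v)\le s\}$. But (3.3) also shows that $u_R\ge cr^\alpha I_0$ on the annulus $\{2s<d(y,\cdot)<4s\}$. Inserting this into (3.3) with $z=y$ gives $u_R(y)\ge cr^\alpha I_0$. This proves the first claim.

For the second, start from $u_R(y)\ge\mathbb E_y[u_R(X_{r^\alpha});\,r^\alpha<\tau_{U\cap B_R}]$. Apply Lemma 2.1(ii) to the set $U\cap B_R$ and the ball $B(w,\kappa r/2)$, and note that $\mathsf e_{U\cap B_R}(y,r)\ge\mathsf e(y,r/2)\ge c\,\mathsf e(y,r)$.

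(iii) If $s\le2r$, use (3.1). Otherwise take $B(w,\kappa r)\subset U\cap B_r$. By (ii) and (3.2),
$$r^\alpha J(r,R)\asymp u_R(w)\asymp u_s(w)J(s,R)\asymp r^\alpha J(r,s)J(s,R).$$
Next, (ii) gives $\int_{B_s}u_R\ge cs^{Q+\alpha}$ for $r\le s\le R$. Hence
$$J(r,R)\ge c\int_r^Rs^{-Q-\alpha-1}\int_{B_s}u_R\,dv\,ds\ge c\log(R/r).$$
So for a large constant $L$ we have $J(s,R)\ge2J(Ls,R)$ whenever $r\le s\le R/L$. Iterating gives the last claim. ∎

**Proposition 3.2.** *For each $\kappa>0$ there are $\omega_*,C>0$ with the following property. Let $U,V$ be open, with $U$ $\kappa$-fat on $[r_0,R]$. For $j\ge0$ put*
$$A_j=\{y\in(U\setminus V)\cap B_R:\ 2^jr_0\le|y|<2^{j+1}r_0\},\qquad \omega_j=\sup_{y\in A_j}\frac{\mathsf e_U(y,|y|)}{|y|^\alpha},$$
*where $\sup\emptyset=0$. If $\sum_j\omega_j\le\omega_*$, then $J_U(r_0,R)\le CJ_V(r_0,R)$.*

*Proof.* Let $r=Kr_0$, where $K\ge16/\kappa$ will depend only on $\kappa$. By (3.1) we may assume $r\le R$. Write $u(y)=\mathbb E_y\tau_{U\cap B_R}$ and $v(y)=\mathbb E_y\tau_{V\cap B_R}$. Until $K$ is chosen, the constants are independent of it.

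By Lemma 3.1 and (2.6), there is $w\in U$ with
$$\kappa r/4\le|w|<r,\qquad \sup_{B_{4r}}u\le Cr^\alpha J_U(r,R)\le Cu(w).\tag{3.4}$$
Let $\sigma=\tau_{U\cap V\cap B_R}$. The strong Markov property gives
$$u(w)\le v(w)+\mathbb E_w[u(X_\sigma);X_\sigma\in B_{r_0}]+\sum_j\mathbb E_w[u(X_\sigma);X_\sigma\in A_j].$$
By (2.4) and (3.4), the second term is at most $CK^{\alpha-Q}u(w)$.

Fix $j$ with $s=2^jr_0<R$. By Lemma 3.1(i),
$$u\le C\omega_js^\alpha J_U(s,R)\quad\text{on }A_j.$$

*Case 1: $s\le2r$.* By Lemma 3.1(ii) and (3.4), $s^\alpha J_U(s,R)\le C\sup_{B_s}u\le Cu(w)$.

*Case 2: $s>2r$.* On $\{X_\sigma\in A_j\}$ the process leaves $B(w,s/2)$ strictly before it leaves $U$. So (2.3) gives $\mathbb P_w(X_\sigma\in A_j)\le Cs^{-\alpha}\mathsf e_U(w,s)$. Also $\mathsf e_U(w,s)J_U(s,R)\le Cu(w)$ by Lemma 3.1(ii).

In both cases the $j$-th term is at most $C\omega_ju(w)$. Therefore
$$u(w)\le v(w)+C(K^{\alpha-Q}+\omega_*)u(w).$$
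Since $Q>\alpha$, we can choose $K$ and $\omega_*$ so that $u(w)\le2v(w)$. By (3.4) and Lemma 3.1(i) for $V$, we get $J_U(r,R)\le CJ_V(r,R)$. Now apply (3.1). ∎

A cone is called $\kappa$-fat if it is $\kappa$-fat on $(0,\infty)$. Every non-empty cone is $\kappa$-fat for some $\kappa$.

**Proposition 3.3.** *Let $\Gamma,\Gamma'$ be $\kappa$-fat cones.*

(i) *There is $\beta(\Gamma)\in[0,\alpha)$ such that $J_\Gamma(r,R)\asymp(R/r)^{\alpha-\beta(\Gamma)}$ for $r\le R$, with constants depending on $\Gamma$ only through $\kappa$. Moreover,* (1.3) *holds.*

(ii) *If $\omega>0$ and $\mathsf e_\Gamma(y,1)\le\omega$ for all $y\in\Gamma\setminus\Gamma'$ with $|y|=1$, then $\beta(\Gamma')\le\beta(\Gamma)+C(\kappa)\omega$.*

(iii) *If $\xi\in V_1\setminus\{0\}$, then $\beta(\{\xi\cdot g_1>0\})=\alpha/2$.*

*Proof.* (i) By scaling, $J_\Gamma(r,R)=J_\Gamma(1,R/r)$. By Lemma 3.1(iii), the function $s\mapsto\log J_\Gamma(1,e^s)$ is additive on $[0,\infty)$ up to an error $C(\kappa)$. By Fekete's lemma it is within $C(\kappa)$ of a linear function, whose slope we call $\alpha-\beta(\Gamma)$. The slope lies in $[\gamma_0,\alpha]$ by Lemma 3.1(iii) and (3.1).

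For $y\in\Gamma$ and $R\ge2|y|$, Lemma 2.1, (3.2) and Lemma 3.1(ii) give
$$\mathbb P_y(\tau_\Gamma>R^\alpha)\asymp R^{-\alpha}\mathsf e_\Gamma(y,R)\asymp R^{-\alpha}\mathsf e_\Gamma(y,2|y|)J_\Gamma(2|y|,R).$$
This yields (1.3).

(ii) We may assume $N=\lfloor\omega_*/\omega\rfloor\ge1$. Proposition 3.2 on $[1,2^N]$ gives $2^{N(\alpha-\beta(\Gamma))}\le C2^{N(\alpha-\beta(\Gamma'))}$, so $\beta(\Gamma')-\beta(\Gamma)\le C/N$.

(iii) The map $g\mapsto\xi\cdot g_1$ is a homomorphism, so it sends $X$ to a one-dimensional symmetric $\alpha$-stable process. The probability that this process stays in a half-line until time $t$ is of order $t^{-1/2}$ [3, Chapter VIII]. ∎

By (1.3), a larger cone has a smaller or equal exponent. By (2.4), $\beta(\mathbb G\setminus\{0\})=0$.

The integrand in (1.4) is measurable. Indeed, by quasi-left continuity, the path up to any time before $\tau_W$ is almost surely relatively compact in the open set $W$. So $r\mapsto J_{\Gamma_{x,r}}(1,R)$ is lower semicontinuous by Fatou's lemma, while $\alpha-\beta(\Gamma)=\lim_{R\to\infty}\log J_\Gamma(1,R)/\log R$ for every cone.

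## 4. Boundary decay

### 4.1. Open sets of finite type

Let $D$ be as in Theorem 1.1. Fix $x\in D$ and $R\le1$. No constant below depends on them. Write
$$U=x^{-1}D,\qquad \Gamma_r=\Gamma_{x,r},\qquad a_k=\sup_{B_1}|P_{x,k}|.$$
Taylor's theorem, the type assumption and the compactness of $\overline D$ give
$$\Big|\rho(xg)-\sum_{k=0}^nP_{x,k}(g)\Big|\le C|g|^{n+\eta}\quad\text{for }|g|\le1,\qquad \max_{0\le k\le n}a_k\ge c.\tag{4.1}$$
This subsection uses only (4.1) and (C).

Divide $[0,R]$ into at most $n+1$ intervals, on each of which one fixed index $k$ maximizes $a_kr^k$. Since $a_0=\rho(x)>0$, the first interval has $k=0$, and the others have $k\ge1$.

Let $[r_-,r_+]$ be one of these intervals, with index $k$, and let $P=P_{x,k}/a_k$. On it, the ratio $a_jr^j/(a_kr^k)$ is at most $r_-/r$ for $j<k$ and at most $r/r_+$ for $j>k$. Also $a_kr^k\ge cr^n$. Hence, for $r_-\le|g|\le r_+$ and $g\neq 0$,
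$$\Big|\frac{\rho(xg)}{a_k}-P(g)\Big|\le\varepsilon(|g|)\,|g|^k,\qquad \varepsilon(r)=C\Big(\Big(\frac{r_-}r\Big)^\eta+\Big(\frac r{r_+}\Big)^\eta\Big).\tag{4.2}$$

Let $Z_\varepsilon=\{g:|P(g)|\le\varepsilon|g|^k\}$. By the Remez inequality [7], a polynomial of degree at most $n$ whose modulus has supremum at least $1$ on a fixed cube has modulus at most $\varepsilon$ on a part of the cube of measure at most $C\varepsilon^{1/n}$. By homogeneity,
$$\operatorname{vol}(Z_\varepsilon\cap B_s)\le C\varepsilon^{1/n}s^Q.\tag{4.3}$$

**Lemma 4.1.** *Suppose $k\ge1$, and let $\Pi=\{P>0\}$. Then*
$$J_U(r_-,r_+)\asymp\exp\int_{r_-}^{r_+}\big(\alpha-\beta(\Gamma_r)\big)\frac{dr}r.\tag{4.4}$$
*If, in addition, for some $\kappa_1>0$,*
$$\operatorname{vol}(B(y,s)\setminus\Pi)\ge\kappa_1s^Q\qquad\text{for all }y\notin\Pi,\ s>0,\tag{4.5}$$
*then $\int_{r_-}^{r_+}|\beta(\Gamma_r)-\beta(\Pi)|\,\frac{dr}r\le C$, where $C$ also depends on $\kappa_1$.*

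*Proof.* Let $K\ge4/\kappa$ be a large constant, to be chosen. If $r_+\le K^2r_-$, both claims follow from (3.1) and $0\le\beta\le\alpha$. Otherwise put
$$I=[Kr_-,r_+/K],\qquad r_*=\sqrt{r_-r_+}.$$
On $I$ we have $\varepsilon(r_*)\le\varepsilon(r)\le CK^{-\eta}$. By (4.2), for $r\in I$,
$$\Gamma_r\triangle\Pi\subset Z_{\varepsilon(r)},\qquad (U\triangle\Pi)\cap\{r/2\le|g|\le2r\}\subset Z_{2\varepsilon(r)}.\tag{4.6}$$
The constants in Steps 1 and 2 do not depend on $K$.

**Step 1. The cones are uniformly fat.** By (C) and (2.6), $U\cap B_{r_*}$ contains a ball $B'$ of radius $\kappa r_*/4$ on which $|g|\ge\kappa r_*/4$. By (4.3) there is a constant $\varepsilon_0>0$ such that $B'\setminus Z_{2\varepsilon_0}$ contains a point $g_0$. We have $\varepsilon(|g_0|)\le CK^{-\eta}$ and $g_0\in U$. So for large $K$, (4.2) forces $P(g_0)>2\varepsilon_0|g_0|^k$.

Dilate $g_0$ to norm $1/2$. The function $P-\varepsilon_0|\cdot|^k$ has a uniformly bounded Lipschitz constant on $B_1$. Hence the cone $\{P>\varepsilon_0|\cdot|^k\}$ is $\kappa'$-fat for a constant $\kappa'>0$. It is contained in $\Pi$ and, for large $K$, in $\Gamma_r$ for every $r\in I$.

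**Step 2. Exit times are small where the sets differ.** Let $r\in I$ and $0\ne y\notin\Gamma_r$. Then $y'=(r/|y|)\circ y\notin U$, so (C) gives
$$\operatorname{vol}(B(y',sr)\setminus U)\ge(\kappa sr)^Q,\qquad 0<s\le1/2.$$
Use (4.6) and (4.3) to replace $U$ by $\Pi$, and then dilate back to $y$. This gives
$$\operatorname{vol}(B(y,s|y|)\setminus\Pi)\ge\big(\kappa^Qs^Q-C\varepsilon(r)^{1/n}\big)|y|^Q,\qquad0<s\le1/2.\tag{4.7}$$
By (4.6) and (4.3) again, we may replace $\Pi$ in (4.7) by $\Gamma_{r'}$, for $r'\in I$, with an extra error $C\varepsilon(r')^{1/n}$. If $|y|\in I$, we may replace it by $U$ with an extra error $C\varepsilon(|y|)^{1/n}$. So Lemma 2.2 gives a constant $\vartheta>0$ such that, in these two situations respectively,
$$\frac{\mathsf e_{\Gamma_{r'}}(y,|y|)}{|y|^\alpha}\le C(\varepsilon(r)+\varepsilon(r'))^\vartheta,\qquad \frac{\mathsf e_U(y,|y|)}{|y|^\alpha}\le C(\varepsilon(r)+\varepsilon(|y|))^\vartheta.\tag{4.8}$$

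**Step 3. Comparison.** A point $y\neq0$ lies outside $U$ exactly when it lies outside $\Gamma_{|y|}$. Therefore (4.8) applies to both ordered pairs $(U,\Gamma_{r_*})$ and $(\Gamma_{r_*},U)$. For each pair, the numbers in Proposition 3.2 on the interval $I$ satisfy $\omega_j\le C\varepsilon(2^jKr_-)^\vartheta$ when $2^jKr_-\in I$, and vanish otherwise. Their sum is at most $CK^{-\eta\vartheta}$.

Fix $K$ so large that Step 1 holds and this sum is at most $\omega_*$. Lemma 3.1(iii), (3.1) and Propositions 3.2 and 3.3(i) then give
$$J_U(r_-,r_+)\asymp J_U(Kr_-,r_+/K)\asymp J_{\Gamma_{r_*}}(Kr_-,r_+/K)\asymp(r_+/r_-)^{\alpha-\beta(\Gamma_{r_*})}.$$
By (4.8) and Proposition 3.3(ii), $|\beta(\Gamma_r)-\beta(\Gamma_{r_*})|\le C\varepsilon(r)^\vartheta$ on $I$. Since $\int_I\varepsilon(r)^\vartheta\,dr/r\le C$, we obtain (4.4).

Now assume (4.5), and let $r\in I$ and $|y|=1$. If $y\notin\Gamma_r$, apply Lemma 2.2 to $\Pi$ using (4.7). If $y\notin\Pi$, apply it to $\Gamma_r$ using (4.5), (4.6) and (4.3). Proposition 3.3(ii) gives $|\beta(\Gamma_r)-\beta(\Pi)|\le C\varepsilon(r)^{\vartheta'}$ for some $\vartheta'>0$. Integrating proves the second claim. ∎

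**Proposition 4.2.** *Let $D$ be as in Theorem 1.1 and $R_0>0$. Then $\mathsf e_D(x,R)\asymp R^\alpha\Psi(x,R)$ for $x\in D$ and $0<R\le R_0$.*

*Proof.* By Lemma 2.1(i) we may assume $R\le1$. Let $r_1<\dots<r_N=R$ be the right endpoints of the intervals above. On the first interval $P\equiv1$, so (4.2) gives $B_{cr_1}\subset U$. Hence $\mathsf e_U(0,r_1)\asymp r_1^\alpha$ and $\Psi(x,r_1)\asymp1$. By (C), $U$ is $\kappa$-fat on $(0,1]$. Since $N\le n+1$, Lemmas 3.1 and 4.1 give
$$\mathsf e_D(x,R)=u_R(0)\asymp r_1^\alpha\prod_{i=2}^NJ_U(r_{i-1},r_i)\asymp R^\alpha\Psi(x,R).\qquad∎$$

### 4.2. Proof of Theorem 1.2

Every polynomial that is homogeneous of degree two has the form $P(g)=q(g_1)+b\cdot g_2$, with $q$ a quadratic form. Let $\mathcal P_\Lambda$ be the class of those with $\sup_{B_1}|P|\le\Lambda$ and $\|b\|\ge1/\Lambda$.

**Lemma 4.3.** *Let $P\in\mathcal P_\Lambda$. The constants below depend on $P$ only through $\Lambda$.*

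(i) *For every $\xi\in V_1$, the ball $B_1$ contains a ball of radius $c$ on which $P\ge c$ and $\xi\cdot g_1\ge c\|\xi\|$.*

(ii) *The cone $\{P>0\}$ is $c$-fat and satisfies* (4.5).

(iii) *The function $P\mapsto\beta(\{P>0\})$ is Hölder continuous on $\mathcal P_\Lambda$.*

*Proof.* (i) Let $w\in V_2$ be the positive multiple of $b$ with $|w|=1/2$. Then $P\ge c$ on $B(w,4c')$ for some constant $c'\le1/8$. We may assume $\|\xi\|=1$. The function $g\mapsto\xi\cdot g_1$ is $1$-Lipschitz and equals $2c'$ at $w'=w\exp(2c'\xi)$. So $B(w',c')$ has the required properties.

(ii) Fatness follows from (i). By the Baker–Campbell–Hausdorff formula,
$$P(yg)=P(y)+\xi_y\cdot g_1+P(g)$$
for some $\xi_y\in V_1$. If $P(y)\le0$, apply (i) to $-P$ and $-\xi_y$, and dilate the resulting ball by $s$. This gives (4.5).

(iii) If $\sup_{B_1}|P-P'|\le\varepsilon$, the two cones agree outside $\{|P|\le\varepsilon|\cdot|^2\}$. Now use (ii), (4.3), Lemma 2.2 and Proposition 3.3(ii). ∎

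*Proof of Theorem 1.2.* We have $P_{x,1}(g)=\nabla_H\rho(x)\cdot g_1$, so $a_1=\|\nabla_H\rho(x)\|$. By compactness there are $\Lambda,\delta_0>0$ such that every $x\in\overline D$ with $\delta_D(x)\le\delta_0$ satisfies one of the conditions
$$\text{(a)}\quad a_1\ge1/\Lambda,\qquad\qquad\text{(b)}\quad P_{x,2}\in\mathcal P_\Lambda.$$
In part (i) of the theorem, (a) always holds.

For each such $x$ there are balls $B^\pm\subset B_1$ of radius $c$ such that
$$\pm\big(\rho(x(r\circ g))-\rho(x)\big)\ge c(a_1r+r^2)\qquad\text{for }g\in B^\pm,\ 0<r\le c.\tag{4.9}$$
In case (a), take the balls of radius $1/4$ about $\pm\nabla_H\rho(x)/(2a_1)$ and use the first order expansion. In case (b), use Lemma 4.3(i) and the second order expansion.

At boundary points, (4.9) provides interior and exterior balls at all small scales. For any $y$, the connected set $B(y,r/2)$ either meets $\partial D$ or lies on one side of it. Hence (C) holds.

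For $\delta_D(x)>\delta_0$, both sides of the asserted estimates are comparable to $1$. So let $\delta=\delta_D(x)\in(0,\delta_0]$, after decreasing $\delta_0$ if necessary. We may also assume $R\le1$. Use (4.9) with the minus sign and $r=\delta$, and the Taylor expansion evaluated at a nearest boundary point. They give
$$a_0=\rho(x)\asymp a_1\delta+\delta^2.\tag{4.10}$$

In case (a), (4.1) holds at $x$ with $n=1$. The interval $[0,1]$ is divided at $1\wedge(a_0/a_1)\asymp\delta$. The half-space $\{P_{x,1}>0\}$ satisfies (4.5) and has exponent $\alpha/2$. So Lemma 4.1 gives $\Psi(x,R)\asymp(1\wedge\delta/R)^{\alpha/2}$. This proves (i). It also proves (1.5) in case (a), where $\ell(x)\asymp1$.

In case (b), we use $n=2$ and have $a_2\asymp1$. The indices $0,1,2$ dominate on $[0,s_0]$, $[s_0,s_1]$ and $[s_1,1]$ respectively, ignoring degenerate intervals, where
$$s_0=1\wedge\frac{a_0}{a_1}\wedge\sqrt{\frac{a_0}{a_2}},\qquad s_1=s_0\vee\Big(1\wedge\frac{a_1}{a_2}\Big).$$
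By (4.10), $s_0\asymp\delta$ and $s_1\asymp\ell(x)$. Lemmas 4.1 and 4.3(ii) give
$$\Psi(x,R)\asymp\Big(\frac{s_0\wedge R}{s_1\wedge R}\Big)^{\alpha/2}\Big(\frac{s_1\wedge R}R\Big)^{\beta(x)},$$
which is (1.5). ∎

## 5. Dirichlet heat kernel estimates

The passage from exit times to heat kernels follows [4, 13]. We include the short arguments. For an open set $U$, the kernel $p_U$ is given by Hunt's formula
$$p_U(t,x,y)=p(t,x,y)-\mathbb E_x[p(t-\tau_U,X_{\tau_U},y);\,\tau_U<t].$$
Since $p$ is bounded away from the diagonal, $p_U$ is symmetric and continuous on $U\times U$ and has the semigroup property, as in [14, Theorem 2.4].

### 5.1. Upper bound

The next proof uses the decomposition of [4, Lemma 2]; see also [10, Lemma 4.2].

**Lemma 5.1.** *For every open $U$, all $x,y\in U$ and $t=r^\alpha$,*
$$p_U(t,x,y)\le C\,\frac{\mathsf e_U(x,r)}t\,\frac{\mathsf e_U(y,r)}t\,p(t,x,y).$$

*Proof.* By symmetry and the semigroup property, it is enough to show
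$$p_U(t,x,y)\le Ct^{-1}\mathsf e_U(x,r)\,p(t,x,y).$$
Let $s=d(x,y)$. If $s\le4r$, use $p_U(t,x,y)\le Cr^{-Q}\mathbb P_x(\tau_U>t/2)$ and Lemma 2.1(i).

Let $s>4r$ and $W=U\cap B(x,r)$. For almost every such $y$,
$$p_U(t,x,y)\le\mathbb E_x[p(t-\tau_W,X_{\tau_W},y);\ \tau_W<t,\ X_{\tau_W}\in U].$$
On $\{d(x,X_{\tau_W})\le s/2\}$ the integrand is at most $Cts^{-Q-\alpha}$, and we use (2.3). On the complement we use (2.2), where $\nu\le Cs^{-Q-\alpha}$ and $p$ has integral $1$. Both parts are at most $C\mathsf e_U(x,r)s^{-Q-\alpha}$. Continuity removes the exceptional set. ∎

### 5.2. Lower bound

**Lemma 5.2.** *If $D$ satisfies* (C), *then for $x,y\in D$ and $0<t\le T$,*
$$p_D(t,x,y)\ge c\,\frac{\mathsf e_D(x,t^{1/\alpha})}t\,\frac{\mathsf e_D(y,t^{1/\alpha})}t\,p(t,x,y).$$

*Proof.* Suppose $B(w,s)\subset D$, $a\le1/2$ and $v,v'\in B(w,as)$. Hunt's formula and (1.2) give
$$p_D((as)^\alpha,v,v')\ge(c-Ca^{Q+\alpha})(as)^{-Q}.$$
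Fix $a$ so that the first factor is positive.

After decreasing $\kappa$, (C) holds for all radii up to $T^{1/\alpha}$. Write $t=2r^\alpha+(a\kappa r)^\alpha$. Choose $B(w,\kappa r)\subset D\cap B(y,r)$, and put $B'=B(w,a\kappa r)$. By the semigroup property, symmetry and Lemma 2.1(ii),
$$\begin{aligned}p_D(t,x,y)&\ge cr^{-Q}\,\mathbb P_x(X_{r^\alpha}\in B',\,r^\alpha<\tau_D)\,\mathbb P_y(X_{r^\alpha}\in B',\,r^\alpha<\tau_D)\\&\ge c\,\frac{\mathsf e_D(x,r)\,\mathsf e_D(y,r)}{r^\alpha\,(r+d(x,y))^{Q+\alpha}}.\end{aligned}$$
Since $r^\alpha\asymp t$, the claim follows from Lemma 2.1(i) and (1.2). ∎

### 5.3. Proof of Theorem 1.1

(i) Lemma 2.1 and (C) give $\mathbb P_x(\tau_D>t)\asymp\mathsf e_D(x,t^{1/\alpha})/t$. Now combine Proposition 4.2 with Lemmas 5.1 and 5.2.

(ii) Let $S_t^D$ be the killed semigroup. By (i), $p_D(T,x,y)\asymp\Psi(x,1)\Psi(y,1)$. So $S_T^D$ is compact and has a non-negative first eigenfunction $\varphi$, and
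$$\varphi=e^{\lambda_1T}S_T^D\varphi\asymp\Psi(\cdot,1).$$
Here $\lambda_1>0$ by (2.1). Applying $S_{t-T}^D$ to the estimate $p_D(T,\cdot,y)\asymp\varphi(\cdot)\varphi(y)$ gives the claim.

(iii) The first assertion is Proposition 4.2 with $R>\operatorname{diam}D$. For the second, let $s=d(x,y)>0$ and $T=(\operatorname{diam}D)^\alpha$. Integrating (i) over $[s^\alpha/2,s^\alpha]$ gives the lower bound.

For the upper bound, the integral over $[s^\alpha,\infty)$ is controlled by (i) and (ii), because $\Psi(x,\cdot)$ is non-increasing and $Q>\alpha$. For $r\le s$, Lemma 3.1(ii),(iii) and Proposition 4.2 give
$$\Psi(x,r)\le C(s/r)^{\alpha-\gamma_0}\Psi(x,s).$$
So the integral over $(0,s^\alpha)$ is at most
$$C\,\Psi(x,s)\Psi(y,s)\int_0^{s^\alpha}\Big(\frac{s^\alpha}t\Big)^{2-2\gamma_0/\alpha}\frac{t\,dt}{s^{Q+\alpha}}\le C\,\Psi(x,s)\Psi(y,s)\,s^{\alpha-Q}.\qquad∎$$

## 6. Characteristic points

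**Lemma 6.1.** *Condition* (U) *holds for $-(-\Delta_H)^{\alpha/2}$ on any Carnot group, and for the conformally invariant fractional sub-Laplacian on $\mathbb H^N$.*

*Proof.* The second operator has a kernel of the form $c(\|g_1\|^4+c'g_2^2)^{-(Q+\alpha)/4}$ [25], for which (U) is clear.

For the first, $\nu(g)dg=c\int_0^\infty\mathbb P(Y_t\in dg)\,t^{-1-\alpha/2}dt$, where $Y$ is horizontal Brownian motion started at $0$. Its first layer is a Euclidean Brownian motion $W$. Putting the non-zero skew form $b\cdot[\cdot,\cdot]$ in normal form, we get $b\cdot(Y_t)_2=\sum_j\mu_jA_t^j$, where the $A^j$ are the Lévy areas of independent planar components $W^j$ of $W$.

Given the process $\|W^j\|$, the variable $A^j_t$ is centered Gaussian [19, Chapter VI, §6]. By rotation invariance, its law given $W_t^j$ equals its law given $\|W_t^j\|$. So the law of $b\cdot(Y_t)_2$ given $W_t$ is a mixture of centered Gaussian laws. Integrating in $t$ gives (U). ∎

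*Proof of Theorem 1.3.* (i) Let $\Pi_\lambda=\{g_2>\lambda\|g_1\|^2\}$. Monotonicity is clear, and continuity follows from Lemma 4.3(iii).

Let $\Gamma$ be any cone and $\omega=\operatorname{vol}(\Gamma\cap B_1)$. Lemma 3.1(i) gives $u_R(v)\le Cs^\alpha J(s,R)$ with $s=r\vee|v|$. In polar coordinates, for $r\le R$,
$$J(r,R)\le1+C\omega\Big(J(r,R)+\int_r^RJ(s,R)\frac{ds}s\Big).$$
If $C\omega\le1/2$, Gronwall's lemma gives $J(r,R)\le2(R/r)^{2C\omega}$, so $\beta(\Gamma)\ge\alpha-2C\omega$. Hence $\beta(\Pi_\lambda)\to\alpha$ as $\lambda\to+\infty$.

The first layer of $X$ is a process of the class (1.1) on the abelian group $V_1$, which has dimension at least two. By (2.4), when started away from $0$, it almost surely stays at a positive distance from $0$. So for almost every starting point, $\tau_{\Pi_\lambda\cap B_R}\uparrow\tau_{B_R}$ almost surely as $\lambda\downarrow-\infty$. The cones $\Pi_\lambda$ with $\lambda\le0$ are uniformly fat. Therefore, for all $R\ge1$,
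$$cR^\alpha\le J_{\mathbb G}(1,R)=\lim_{\lambda\to-\infty}J_{\Pi_\lambda}(1,R)\le CR^{\alpha-\inf_\lambda\beta(\Pi_\lambda)}.$$
Hence the infimum is $0$.

(ii) Put $\zeta(g)=b\cdot g_2$, $H=\{\zeta>0\}$ and $h=\zeta_+^{\alpha/4}$. By dominated convergence, $\mathcal Lh$ is continuous on $H$. It is homogeneous of degree $-\alpha/2$.

**Step 1. We show that $\mathcal Lh\le0$ and $\mathcal Lh\not\equiv0$ on $H$.** By homogeneity, let $\zeta(x)=1$. Define $\xi\in V_1$ by $\xi\cdot g_1=\frac12b\cdot[x_1,g_1]$. Then
$$\zeta(xg^{\pm1})=1\pm(\zeta(g)+\xi\cdot g_1).$$
Put
$$\psi(s)=(1+s)^{\alpha/4}+(1-s)_+^{\alpha/4}-2,\qquad F(\xi)=\int_{\{|\zeta(g)+\xi\cdot g_1|>1\}}\nu(g)\,dg.$$
By (1.1), $F(\xi)\le C(1+\|\xi\|)^\alpha$. By (U), $\mu\mapsto F(\mu\xi)$ is non-decreasing on $[0,\infty)$. If $\xi\ne0$, it tends to infinity by Fatou's lemma.

By scaling, the $\nu$-measure of $\{|\zeta(g)+\xi\cdot g_1|>s\}$ is $s^{-\alpha/2}F(\xi/\sqrt s)$. Therefore
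$$2\mathcal Lh(x)=\int_0^\infty\psi'(s)\,s^{-\alpha/2}F(\xi/\sqrt s)\,ds,$$
and the integral converges absolutely.

The function $s_+^{\alpha/4}$ is harmonic on $(0,\infty)$ for the one-dimensional fractional Laplacian of order $\alpha/2$; see, for example, [10, Lemma 3.1]. That is, $\int_0^\infty\psi(s)s^{-1-\alpha/2}ds=0$. Integration by parts gives $\int_0^\infty\psi'(s)s^{-\alpha/2}ds=0$. Hence
$$2\mathcal Lh(x)=\int_0^\infty\psi'(s)\,s^{-\alpha/2}\big(F(\xi/\sqrt s)-F(\xi)\big)\,ds.$$
Since $\psi'<0$ on $(0,1)$ and $\psi'>0$ on $(1,\infty)$, the integrand is non-positive. If $\xi\ne0$, it is negative for small $s$. Points with $\xi\ne0$ exist because $V_2=[V_1,V_1]$.

**Step 2. Conclusion.** Let $y\in W$, with $W$ open and relatively compact in $H$. Write $h=h_1+h_2$, where $h_1\in C_c^\infty(H)$ and $h_2\ge0$ vanishes near $\overline W$. Dynkin's formula for $h_1$ and (2.2) for $h_2$ give
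$$h(y)=\mathbb E_yh(X_{\tau_W})+\mathbb E_y\int_0^{\tau_W}(-\mathcal Lh)(X_t)\,dt.$$
Letting $W\uparrow H$, we obtain
$$\int_0^\infty\mathbb E_y[-\mathcal Lh(X_t);\,t<\tau_H]\,dt\le h(y)<\infty.$$
By Step 1 there is a ball $B'\subset H\cap B_1$ on which $-\mathcal Lh\ge c$. So $-\mathcal Lh\ge ct^{-1/2}$ on $t^{1/\alpha}\circ B'$. By Lemma 2.1 and (1.3), for $t\ge1$ the last integrand is at least
$$ct^{-1/2}\,\mathbb P_y(\tau_H>t)\ge ct^{-1/2-\beta(H)/\alpha}.$$
Convergence of the integral forces $\beta(H)>\alpha/2$. ∎

*Proof of Corollary 1.4.* By Lemma 4.3(iii), $\beta(\cdot)$ is continuous near the compact set $\Sigma$. So $\beta_D$ is attained when $\Sigma\neq\emptyset$.

(i) We have $|u|\le\|f\|_\infty\mathbb E_\cdot\tau_D$, and $u\ge\int_1^2S^D_tf\,dt$ if $f\ge0$. Now apply Theorems 1.1 and 1.2.

(ii) Let $\|f\|_\infty\le1$, $\gamma\le\alpha/2$ and $\gamma<\beta_D$. Near $\Sigma$ we have $\beta(x)\ge\gamma$ and $\delta_D\le\ell\le C$. Away from $\Sigma$ we have $\ell\asymp1$. So (i) gives $|u|\le C\delta_D^\gamma$.

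Let $S_t$ be the semigroup of $X$. For $z\notin D$,
$$|S_su(z)|\le C\,\mathbb E_z\,d(z,X_s)^\gamma\le Cs^{\gamma/\alpha}.$$
For every $x\in\mathbb G$, the strong Markov property gives
$$S_tu(x)-u(x)=\mathbb E_x[S_{t-\tau_D}u(X_{\tau_D});\,\tau_D\le t]-\int_0^tS_s^Df(x)\,ds.$$
As $u$ is bounded, it follows that $\|S_tu-u\|_\infty\le Ct^{\gamma/\alpha}$ for all $t>0$.

The heat kernel of $\Delta_H$ is a Schwartz function [18], so $\|\nabla_He^{s\Delta_H}v\|_\infty\le Cs^{-1/2}\|v\|_\infty$. By subordination, $S_tv$ has Lipschitz constant at most $Ct^{-1/\alpha}\|v\|_\infty$. Since $\gamma<1$, the telescoping identity
$$S_tu=\sum_{j\ge0}S_{2^jt}(u-S_{2^jt}u)$$
shows that $S_tu$ has Lipschitz constant at most $Ct^{(\gamma-1)/\alpha}$. Taking $t=d(x,y)^\alpha$ gives $|u(x)-u(y)|\le Cd(x,y)^\gamma$.

Now let $f=1$. A point where a non-zero linear function of $x_1$ attains its maximum over $\overline D$ is a non-characteristic boundary point. Near it $u\asymp\delta_D^{\alpha/2}$, which excludes $\gamma>\alpha/2$. For $z\in\Sigma$, (C) provides points $x\to z$ with $\delta_D(x)\asymp d(x,z)$. At these points $\ell(x)\asymp\delta_D(x)$, because $\nabla_H\rho$ is Lipschitz. Thus $u(x)\asymp\delta_D(x)^{\beta(x)}$ with $\beta(x)\to\beta(z)$, which excludes $\gamma>\beta_D$.

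(iii) Let $z\in\Sigma$. In step two, left translations are affine, so $z^{-1}D$ is convex. Its defining function $g\mapsto\rho(zg)$ has Euclidean gradient $(0,b)$ at $0$, with $b\ne0$. Hence $z^{-1}D\subset\{b\cdot g_2>0\}$.

If $P_{z,2}(g)>0$, then $r\circ g\in z^{-1}D$ for small $r$. So $\{P_{z,2}>0\}\subset\{b\cdot g_2>0\}$, and Theorem 1.3(ii) gives $\beta(z)>\alpha/2$. The last assertion follows from (i), since $\ell(x)\to0$ and $\beta(x)\to\beta(z)$ as $x\to z$. ∎

## 7. Examples

In both examples $\mathbb G=\mathbb H^N$ and $\Pi_\lambda=\{g_2>\lambda\|g_1\|^2\}$.

**Example 7.1.** Let
$$D_\lambda=\{g_2>\lambda\|g_1\|^2+\|g_1\|^4+g_2^2\}.$$
This set is bounded. All critical values of its defining function are at least $1/4$, so its boundary is real analytic. The origin is characteristic, and $\{P_{0,2}>0\}=\Pi_\lambda$.

Given any $\gamma\in(0,\alpha)$, Theorem 1.3(i) provides $\lambda$ with $\beta(\Pi_\lambda)=\gamma$. By Lemma 4.3(iii), $\beta(\cdot)$ is Hölder continuous near $0$. So Corollary 1.4(i) gives
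$$\mathbb E_x\tau_{D_\lambda}\asymp\delta_{D_\lambda}(x)^\gamma\qquad\text{as }x\to0\text{ with }\delta_{D_\lambda}(x)\asymp|x|.$$
Thus every decay exponent in $(0,\alpha)$ occurs, for every kernel satisfying (1.1).

**Example 7.2.** Every bounded convex $C^{2,\eta}$ open set has a characteristic point. Otherwise, rotating $\nabla_H\rho$ by the complex structure would give a non-vanishing continuous tangent field on an even-dimensional sphere. So under (U), Corollary 1.4(iii) shows that the Euclidean form of the heat kernel lower bound, with factors $1\wedge\delta_D^{\alpha/2}/\sqrt t$, fails in every such set.

For the Euclidean ball of radius $R$ centered at $0$, the cone at the south pole is $\Pi_{1/(2R)}$. Its exponent therefore depends on the radius, and tends to $\alpha$ as $R\to0$.

## References

[1] F. Abedin and G. Tralli. Boundary regularity for subelliptic equations in the Heisenberg group. arXiv:2506.05151.

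[2] R. Bañuelos and K. Bogdan. Symmetric stable processes in cones. *Potential Anal.* 21, 2004.

[3] J. Bertoin. *Lévy Processes*. Cambridge University Press, 1996.

[4] K. Bogdan, T. Grzywny and M. Ryznar. Heat kernel estimates for the fractional Laplacian with Dirichlet conditions. *Ann. Probab.* 38, 2010.

[5] K. Bogdan, T. Kulczycki and M. Kwaśnicki. Estimates and structure of α-harmonic functions. *Probab. Theory Related Fields* 140, 2008.

[6] K. Bogdan, T. Kumagai and M. Kwaśnicki. Boundary Harnack inequality for Markov processes with jumps. *Trans. Amer. Math. Soc.* 367, 2015.

[7] Yu. A. Brudnyi and M. I. Ganzburg. On an extremal problem for polynomials in n variables. *Math. USSR Izv.* 7, 1973.

[8] L. Capogna and N. Garofalo. Ahlfors type estimates for perimeter measures in Carnot–Carathéodory spaces. *J. Geom. Anal.* 16, 2006.

[9] Z.-Q. Chen, P. Kim and R. Song. Heat kernel estimates for the Dirichlet fractional Laplacian. *J. Eur. Math. Soc.* 12, 2010.

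[10] Z.-Q. Chen, E. Hu and G. Zhao. Dirichlet heat kernel estimates for rectilinear stable processes. arXiv preprint, 2023.

[11] Z.-Q. Chen and T. Kumagai. Heat kernel estimates for jump processes of mixed types on metric measure spaces. *Probab. Theory Related Fields* 140, 2008.

[12] Z.-Q. Chen, T. Kumagai and J. Wang. Stability of heat kernel estimates for symmetric non-local Dirichlet forms. *Mem. Amer. Math. Soc.* 271, 2021.

[13] S. Cho, P. Kim, R. Song and Z. Vondraček. Factorization and estimates of Dirichlet heat kernels for non-local operators with critical killings. *J. Math. Pures Appl.* 143, 2020.

[14] K. L. Chung and Z. Zhao. *From Brownian Motion to Schrödinger's Equation*. Springer, 1995.

[15] F. Ferrari and B. Franchi. Harnack inequality for fractional sub-Laplacians in Carnot groups. *Math. Z.* 279, 2015.

[16] R. L. Frank, M. d. M. González, D. D. Monticelli and J. Tan. An extension problem for the CR fractional Laplacian. *Adv. Math.* 270, 2015.

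[17] M. Gordina, L. Luo, A. Pinamonti and R. Sarkar. Heat content and spectrum for subordinated sub-Laplacians. arXiv:2609.04045.

[18] G. B. Folland and E. M. Stein. *Hardy Spaces on Homogeneous Groups*. Princeton University Press, 1982.

[19] N. Ikeda and S. Watanabe. *Stochastic Differential Equations and Diffusion Processes*, second edition. North-Holland, 1989.

[20] D. Jerison. The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I and II. *J. Funct. Anal.* 43, 1981.

[21] M. Manfredini, G. Palatucci, M. Piccinini and S. Polidoro. Hölder continuity and boundedness estimates for nonlinear fractional equations in the Heisenberg group. *J. Geom. Anal.* 33, 2023.

[22] R. Monti and D. Morbidelli. Regular domains in homogeneous groups. *Trans. Amer. Math. Soc.* 357, 2005.

[23] G. Palatucci and M. Piccinini. Nonlinear fractional equations in the Heisenberg group. arXiv:2307.16763.

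[24] X. Ros-Oton and J. Serra. The Dirichlet problem for the fractional Laplacian: regularity up to the boundary. *J. Math. Pures Appl.* 101, 2014.

[25] L. Roncal and S. Thangavelu. Hardy's inequality for fractional powers of the sublaplacian on the Heisenberg group. *Adv. Math.* 302, 2016.

[26] R. Sarkar. Fractional heat content asymptotics for Carnot groups. arXiv:2601.04088.

[27] S. E. Warschawski. On conformal mapping of infinite strips. *Trans. Amer. Math. Soc.* 51, 1942.
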